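\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}

\title[Genus zero does not determine genus one on CY3]{Calabi--Yau threefolds with the same genus zero theory and different genus one Gopakumar--Vafa invariants}
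\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the genus zero enumerative geometry of a Calabi--Yau threefold, together with its diffeomorphism type, does not determine its higher genus enumerative geometry. We construct two diffeomorphic, simply connected, projective Calabi--Yau threefolds of Picard number one whose genus zero Gopakumar--Vafa invariants agree in every degree. They have the same quantum cohomology and the same genus zero quantum $K$-theory, but their genus one invariants in degree four differ by $4$.

Both threefolds are smoothings of two blown-up scrolls glued along a $K3$ surface. The two gluings differ by an angle in the $K3$ lattice. In the degeneration formula, this angle is detected by loops and not by trees.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Main result}
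By a theorem of Y.-C.~Chou and Y.-P.~Lee \cite{CL}, the Gopakumar--Vafa invariants (GV), the Gromov--Witten invariants (GW) and the quantum $K$-invariants (QK) of a Calabi--Yau threefold (CY3) carry the same information in genus zero. This paper shows that this information does not determine the invariants of higher genus, even for simply connected threefolds with one K\"ahler parameter.

\begin{maintheorem}
There are simply connected projective Calabi--Yau threefolds $X_0$ and $X_1$ of Picard number one such that
\[
\GV_{0,d}(X_1)=\GV_{0,d}(X_0)\quad\text{for all } d\geq 1,
\qquad
\GV_{1,4}(X_1)=\GV_{1,4}(X_0)+4 .
\]
Moreover, there is a diffeomorphism $X_0\to X_1$ which identifies the ample generators, the Chern classes, and all genus zero Gromov--Witten and quantum $K$-invariants, descendants included.
\end{maintheorem}

The Hodge numbers are $(h^{1,1},h^{2,1})=(1,7)$, and the ample generator $L$ has $L^3=59$ and $c_2\cdot L=74$. The statement which is actually proved is Theorem~\ref{t:main}.

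\subsection{Genus zero and higher genus on Calabi--Yau threefolds}
Chou and Lee propose GV as the basic invariants, to which every other numerical curve count on a CY3 should reduce. It is natural to ask whether the basic set can be cut down to its genus zero part, and several results point in that direction. When the quantum cohomology of a variety is semisimple, genus zero determines all genera, by the work of A.~Givental and C.~Teleman \cite{Te}. A CY3 is never semisimple, but the holomorphic anomaly equation of Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} predicts its genus one potential from genus zero data, up to a holomorphic ambiguity. For the quintic the prediction is a theorem of A.~Zinger \cite{Zi}; see also \cite{EFM}. In one-parameter models the ambiguity is customarily fixed from the Chern numbers and the singularities of the Picard--Fuchs operator, so that genus one numbers are attached to the operator itself, as in \cite{ES}.

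The Main Theorem shows that no rule of this kind holds for all CY3. The threefolds $X_0$ and $X_1$ have the same Yukawa coupling, and the same $A$-model variation of Hodge structure with its $\widehat\Gamma$-integral structure. Hence they have the same Picard--Fuchs operator, if they have one. (We do not construct their mirrors.) Their genus one potentials are different. In particular, any extension of the equivalence of \cite{CL} to higher genus involves information which genus zero does not contain. There is no conflict with K.~Costello's theorem \cite{Co}, which uses the genus zero theory of the symmetric products of $X$.

Diffeomorphic CY3 with different curve counts have been known since the example of M.~Gross and Y.~Ruan \cite{Gr,Ru}; for others see \cite{KKRS,G+}. Those pairs are already distinguished in genus zero. In another direction, free quotients of one CY3 by different groups of the same order have the same Chern numbers (see \cite[Appendix~B.3]{Mc}), and their rational curves all come from the common cover. Such quotients are distinguished by their fundamental groups. We know of no earlier pair of diffeomorphic CY3 whose curve counts agree in genus zero and differ in higher genus.

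Our construction uses the smoothing theorem of Y.~Kawamata and Y.~Namikawa \cite{KN}, in the setting studied by A.~Tyurin \cite{Ty}. N.-H.~Lee \cite{Le} used the same theorem to produce CY3 of Picard number one. The idea of prescribing a gluing by the relative position of two sublattices of the $K3$ lattice is borrowed from the twisted connected sums of $G_2$ geometry \cite{CHNP}, where the angles between the sublattices also play a role \cite{CGN}. The use of $K3$ monodromy to constrain relative invariants goes back to D.~Maulik and R.~Pandharipande \cite{MP}.

\subsection{Contents of the paper}
In Section~\ref{s:1} we state Theorem~\ref{t:main} and deduce the Main Theorem from it. Section~\ref{s:2} collects the tools: smoothing, the degeneration formula, and three results of V.~Nikulin. The threefolds are constructed in Section~\ref{s:3}. In Section~\ref{s:4} their invariants are compared graph by graph.

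\section{GW, GV, QK and the two threefolds}\label{s:1}

\subsection{GW, GV, and QK}
A CY3 is a smooth complex projective threefold $X$ with $K_X=0$ and $H^1(\OO_X)=0$. Suppose that $X$ has torsion free homology and that $H^2(X,\Z)=\Z L$ with $L$ ample. Curve classes are then labeled by their degree $d$, and for $d\geq1$ we put
\[
\GW_{g,d}(X):=\deg\,[\M_{g,0}(X,d)]^{\vir}.
\]
The numbers $\GV_{g,d}$ are defined from these by the formula of Gopakumar and Vafa \cite{GV}. In genus zero and one it reads
\begin{equation}\label{e:GV}
\GW_{0,d}=\sum_{k\mid d}\frac{\GV_{0,d/k}}{k^3},\qquad
\GW_{1,d}=\sum_{k\mid d}\frac1k\Big(\GV_{1,d/k}+\frac1{12}\GV_{0,d/k}\Big).
\end{equation}

By the dimension constraint and the string, dilaton and divisor equations, the numbers $\GW_{0,d}$ and the cohomology ring determine all genus zero GW with descendants. The genus zero QK are the Euler characteristics on $\M_{0,n}(X,d)$ of the virtual structure sheaf, twisted by cotangent lines and by classes from the topological $K$-group $K^0(X)$. They are determined by the numbers $\GV_{0,d}$ and by the ring $K^0(X)$ with its Chern character and Euler pairing. This is \cite[Main Theorem]{CL}; see also \cite{GT}.

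\subsection{The two threefolds}

\begin{theorem}\label{t:main}
There are Calabi--Yau threefolds $X_0$ and $X_1$ with the following properties.
\begin{enumerate}
\item Each is simply connected, has torsion free homology, and has $H^2(X_\epsilon,\Z)=\Z L$, with
\[
L^3=59,\qquad c_2\cdot L=74,\qquad b_3=16 .
\]
\item $\GW_{g,d}(X_0)=\GW_{g,d}(X_1)$ if $g=0$ or if $d\leq 3$.
\item $\GW_{1,4}(X_1)-\GW_{1,4}(X_0)=4$.
\end{enumerate}
\end{theorem}

Part (1) is proved in Section~\ref{s:3}, and parts (2) and (3) in Section~\ref{s:4}.

\subsection{From Theorem~\ref{t:main} to Main Theorem}

\begin{proposition}
The Main Theorem follows from Theorem~\ref{t:main}.
\end{proposition}

\begin{proof}
By Wall's theorem \cite{Wa}, a closed, oriented, simply connected spin $6$-manifold with torsion free homology is determined up to oriented diffeomorphism by $b_3$, the cubic form on $H^2$, and the linear form $p_1$. Here $p_1=-2c_2$, so (1) gives an oriented diffeomorphism $X_0\to X_1$. It preserves $L$, since $L^3>0$, and therefore the Chern classes and the Euler pairing. By (2) and the discussion above it identifies all genus zero invariants. Finally, (2), (3) and \eqref{e:GV} give the assertions on GV.
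\end{proof}

\section{Smoothing, degeneration, and $K3$ lattices}\label{s:2}

\subsection{Smoothing}
A \emph{block} is a pair $(Z,S)$, where $Z$ is a smooth projective rational threefold and $S\in|-K_Z|$ is a $K3$ surface. Note that $Z$ is simply connected, $H^{>0}(\OO_Z)=0$, and $H^3(Z,\Z)$ is torsion free. The next statement is standard; compare \cite{Le}.

\begin{proposition}\label{p:smooth}
Let $(Z_1,S)$ and $(Z_2,S)$ be blocks with the same surface $S$. Assume that
\begin{itemize}
\item[(a)] the normal bundles of $S$ are $u$ and $-u$, with $u\in H^2(S,\Z)$ primitive;
\item[(b)] some ample $\Q$-divisors on $Z_1$ and $Z_2$ have the same restriction to $S$;
\item[(c)] the images of $H^2(Z_1,\Z)$ and $H^2(Z_2,\Z)$ generate a primitive sublattice $\Lambda\subset H^2(S,\Z)$.
\end{itemize}
Then $W=Z_1\cup_SZ_2$ is a fiber of a projective family over a smooth curve, with smooth total space. A nearby fiber $X$ is a simply connected CY3 with torsion free homology, and
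\[
b_2(X)=b_2(Z_1)+b_2(Z_2)-\rk\Lambda-1,\qquad e(X)=e(Z_1)+e(Z_2)-48 .
\]
Every line bundle on $W$ deforms to $X$.
\end{proposition}

\begin{proof}
The variety $W$ is projective and $d$-semistable, its dualizing sheaf is trivial, and $H^1(\OO_W)=H^2(\OO_W)=H^1(\OO_{Z_i})=0$. Under these conditions \cite[Theorem~4.2]{KN} gives a smoothing over a disc with smooth total space. Line bundles extend because $H^2(\OO_W)=0$, so the family is projective. By Artin approximation in the Hilbert scheme we may take the base to be an algebraic curve. Since $H^1(\OO_W)=0$, the nearby fibers are CY3.

Topologically, $X=U_1\cup_\Sigma U_2$. Here $U_i$ is the complement of a tubular neighborhood of $S$ in $Z_i$, and $\Sigma\to S$ is the circle bundle of $u$. As $u$ is primitive, $\Sigma$ is simply connected and $H^2(\Sigma)=H^2(S)/\Z u$. The group $\pi_1(U_i)$ is normally generated by a fiber of $\Sigma$, hence trivial. So $X$ is simply connected.

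The Gysin sequence shows that $H^2(U_i)=H^2(Z_i)/\Z S$. It also shows that $H^3(U_i)$ is an extension of a subgroup of $H^2(S)$ by $H^3(Z_i)$, hence torsion free. Consider the Mayer--Vietoris sequence
\[
0\to H^2(X)\to \bigoplus_i H^2(U_i)\to H^2(\Sigma)\to H^3(X)\to \bigoplus_iH^3(U_i).
\]
The image in $H^2(\Sigma)$ is $\Lambda/\Z u$. This gives $b_2(X)$, and by (c) it shows that $H^3(X)$ is torsion free. By Poincar\'e duality and universal coefficients, all the homology is torsion free. The formula for $e(X)$ follows from the same decomposition.
\end{proof}

\subsection{The degeneration formula}\label{s:deg}
Suppose in addition that $\xi_i$ are nef line bundles on $Z_i$ such that $\xi_i+\frac12S$ is ample, that $\xi_1$ and $\xi_2+S$ glue to a line bundle $L$ on $W$, and that $L$ generates $H^2(X,\Z)$.

Let $\mu=(\mu_1,\dots,\mu_k)$ be a sequence of positive integers, $k\geq0$. The space $\M_g(Z_i/S,\beta,\mu)$ of connected relative stable maps with contact orders $\mu$ has virtual dimension $k$, because $S$ is anticanonical. Evaluation at the contact points defines
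\[
\Theta_i(g,n,\mu):=\sum_{\xi_i\cdot\beta=n,\ S\cdot\beta=|\mu|}\ev_*[\M_g(Z_i/S,\beta,\mu)]^{\vir}\ \in H_{2k}(S^k,\Q).
\]
The sum is finite. This class is algebraic, and it is invariant under deformations of $(Z_i,S,\xi_i)$. For $k=0$ it is a number. For $k\geq1$, after a choice of one of the factors, it gives by Poincar\'e duality a map
\begin{equation}\label{e:op}
H^2(S,\Q)^{\otimes(k-1)}\longrightarrow H^2(S,\Q).
\end{equation}

J.~Li's degeneration formula \cite{Li} takes the form
\begin{equation}\label{e:deg}
\GW_{g,d}(X)=\sum_{G}\frac{\prod_e\mu_e}{|\Aut G|}\ \Big\langle\bigotimes_v\Theta_{i(v)}(g_v,n_v,\mu_v)\Big\rangle_G .
\end{equation}
Here $G$ runs over connected bipartite graphs, with multiple edges allowed. A vertex $v$ has a side $i(v)\in\{1,2\}$ and labels $g_v,n_v\geq0$. An edge $e$ has a weight $\mu_e\geq1$, and $\mu_v$ lists the weights at $v$. The labels satisfy
\begin{equation}\label{e:gd}
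g=\sum_vg_v+b_1(G),\qquad d=\sum_vn_v+\sum_e\mu_e .
\end{equation}
The bracket denotes contraction along the edges by the intersection pairing of $S$.

\subsection{$K3$ lattices}\label{s:nik}
Let $\Lambda_{K3}$ be the even unimodular lattice of signature $(3,19)$, and $U$ the hyperbolic plane. A \emph{root} is a vector of square $-2$. Let $\Lambda$ be an even lattice of signature $(1,\rho-1)$ whose discriminant group is a $2$-group, with minimal number of generators $\ell$. We use the following results of Nikulin.

\smallskip
\textbf{(N1)} \cite[Theorem~1.12.2]{N1}. The lattice $\Lambda$ embeds primitively in $\Lambda_{K3}$ if $\ell<22-\rho$. It also does so if $\ell=22-\rho$ and $\det\Lambda\equiv\pm\det K$ modulo $(\Z_2^\times)^2$, where $K$ is a $2$-adic lattice of rank $\ell$ with the discriminant form of $\Lambda$.

\smallskip
\textbf{(N2)} \cite[Theorem~1.14.4 and Corollary~1.13.5]{N1}. If $\ell+3\leq22-\rho$, the primitive embedding is unique up to isometries of $\Lambda_{K3}$, and $\Lambda^\perp$ has $U$ as an orthogonal summand.

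\smallskip
\textbf{(N3)} \cite[Theorem~4.2.2]{N2}. Suppose that the invariant lattice of a non-symplectic involution of a $K3$ surface has rank $7$ and discriminant group $(\Z/2)^7$. Then the fixed locus is a smooth connected curve of genus $4$.

\smallskip
For the Torelli theorem and the surjectivity of the period map we refer to \cite{Hu}.

\section{Construction of $X_0$ and $X_1$}\label{s:3}

\subsection{Outline of the construction}

\textbf{(1)}. In Section~\ref{s:lat} we define two lattices $\Lambda_0$ and $\Lambda_1$ of rank $14$. Over $\Q$, each is spanned by a lattice $V$ of rank $6$ and two lattices $D_1$, $D_2$ of rank $4$ orthogonal to $V$. In $\Lambda_0$ the lattices $D_1$ and $D_2$ are orthogonal, and in $\Lambda_1$ they meet at the angle $\pi/4$.

\textbf{(2)}. In Sections~\ref{s:curves} and \ref{s:scroll} we show that a $K3$ surface $S$ with Picard lattice $\Lambda_\epsilon$ is an anticanonical divisor in two $\PP^1$-bundles $Y_1$, $Y_2$ over quartic del Pezzo surfaces. The construction of $Y_i$ uses only $V$ and $D_i$.

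\textbf{(3)}. In Section~\ref{s:glue} we blow up one rational curve in each $Y_i$, glue along $S$, and smooth.

\subsection{Two lattices}\label{s:lat}
Let $M$ be the even lattice with basis $e_1,f_1,H_1,e_2,f_2,H_2$ and Gram matrix
\[
\begin{pmatrix}J&J'\\J'&J\end{pmatrix},\qquad
J=\begin{pmatrix}0&1&3\\1&0&3\\3&3&12\end{pmatrix},\qquad
J'=\begin{pmatrix}1&1&3\\1&2&5\\3&5&15\end{pmatrix}.
\]
The leading principal minors of $J+J'$ are $1,-2,2$, and those of $J-J'$ are $-1,2,-2$. So $M$ has signature $(1,5)$ and determinant $-4$. Exchanging the indices $1$ and $2$ is an isometry. Put
\[
V:=2M+\Z H_1+\Z H_2,
\]
and define the following elements of $V$:
\[
K_i:=2(e_i+f_i),\qquad r:=K_1+K_2-H_1-H_2,\qquad C_i:=3H_i-H_{3-i}-K_i .
\]
Their products with the basis are
\[
\begin{array}{c|cccccc}
 & e_1&f_1&H_1&e_2&f_2&H_2\\ \hline
K_1&2&2&12&4&6&16\\
r&0&0&1&0&0&1\\
C_1&4&2&9&2&6&17
\end{array}
\]
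Hence $K_i^2=8$, $r^2=C_i^2=-2$, $K_i\cdot r=0$ and $C_i\cdot r=2$.

Let $D\subset\Z^4$ be the root lattice of vectors with even coordinate sum, with the Euclidean product $\langle\,,\rangle$. Its dual $D^*$ is generated by $D$ and
\[
s=(1,0,0,0),\qquad t=(\tfrac12,\tfrac12,\tfrac12,\tfrac12),
\]
and these two vectors form a basis of $D^*/D\cong(\Z/2)^2$. Every $\lambda\in D^*$ has $|\lambda|^2\in\Z$. The linear map
\[
\theta(z_1,z_2,z_3,z_4)=(z_3-z_2,\ z_1-z_4,\ -z_1-z_4,\ z_2+z_3)
\]
is skew, and
\[
\theta^2=-2,\qquad \theta(D^*)=D,\qquad \theta(D)=2D^* .
\]
The vectors $\theta s=(0,1,-1,0)$ and $\theta t=(0,0,-1,1)$ are orthogonal to both $s$ and $t$.

Take two copies $D_1^*$, $D_2^*$ of $D^*$. For $\epsilon\in\{0,1\}$ define
\[
Q_\epsilon(\lambda_1,\lambda_2):=2|\lambda_1|^2+2|\lambda_2|^2+2\epsilon\langle\lambda_1,\theta\lambda_2\rangle .
\]
This makes $D_1^*\oplus D_2^*$ an even positive definite lattice, of determinant $16$ if $\epsilon=0$ and $1$ if $\epsilon=1$. On $D_1\oplus D_2$ the values of $Q_\epsilon$ are divisible by $4$. Give $M\oplus D_1^*\oplus D_2^*$ the form
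\[
(x+\lambda_1+\lambda_2)^2:=x^2-Q_\epsilon(\lambda_1,\lambda_2),
\]
and define the sublattices
\[
P_i:=\Z(e_i+s_i)+\Z(f_i+t_i)+D_i,\qquad
\Lambda_\epsilon:=P_1+P_2+\Z H_1+\Z H_2 .
\]
These sums are direct as sums of groups. We have
\[
\Lambda_\epsilon\cap M=V,\qquad \Lambda_\epsilon\cap(D_1^*\oplus D_2^*)=D_1\oplus D_2 .
\]
The lattice $P_i$ has rank $6$ and determinant $-2^6$, and all its products are even. So it is a unimodular lattice with the form multiplied by $2$. It contains $K_i$ and is orthogonal to $r$. We write $\bar y$ for the projection of $y\in\Lambda_\epsilon$ to $M$.

\begin{lemma}\label{l:lat}
\begin{enumerate}
\item $\Lambda_\epsilon$ embeds primitively in $\Lambda_{K3}$.
\item Let $y\in\Lambda_\epsilon$ be nonzero, with $y^2\geq-2$. Then either $\bar y\neq0$ and $\bar y^2\geq0$, or $y$ is a root of $V$.
\item If $x$ and $x'$ are roots of $V$, then $x\equiv r$ modulo $2M$, and
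\begin{equation}\label{e:cong}
x\cdot x'\equiv2,\qquad x\cdot K_i\equiv 0,\qquad x\cdot H_1\equiv x\cdot H_2 \pmod 4 .
\end{equation}
Moreover $x\cdot H_i$ is odd, while $x\cdot e_i$ and $x\cdot f_i$ are even.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lattice $\Lambda_\epsilon$ is even, of signature $(1,13)$. It has index $16$ in $M\oplus D_1^*\oplus D_2^*$, so its discriminant group is a $2$-group. For both values of $\epsilon$, the Gram matrix of the six vectors $e_i+s_i$, $f_i+t_i$, $H_i$ is obtained from that of $M$ by replacing $J$ with
\[
J_1=\begin{pmatrix}-2&0&3\\0&-2&3\\3&3&12\end{pmatrix}.
\]
Its determinant is
\[
\det(J_1+J')\det(J_1-J')=133\cdot(-21)\equiv-1\pmod 8 .
\]
These vectors therefore span an orthogonal summand of $\Lambda_\epsilon\otimes\Z_2$. The complement $K$ has rank $8$, and $\det K\equiv-\det\Lambda_\epsilon$ modulo $(\Z_2^\times)^2$. Thus $\ell\leq8$, and (N1) applies whether or not $\ell=8$.

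(2) This is clear if $y=\bar y$. Otherwise $\bar y^2\geq y^2+2\geq0$. If $\bar y=0$, then $y\in D_1\oplus D_2$ and $y^2\leq-4$, which is excluded.

(3) The group $V/2M$ consists of $0$, $H_1$, $H_2$ and $r$. Vectors in the first three classes have square divisible by $4$, so $x\equiv r$. This gives the parities, and $x\cdot K_i\in4\Z$. Since $M$ is even, $y\equiv x$ implies $(x-y)^2\in8\Z$. Apply this to $y=x'$, and to $y=H_2-H_1$, which has square $-6$.
\end{proof}

By (1) there is a projective $K3$ surface $S=S_\epsilon$ with $\Pic S=\Lambda_\epsilon$. By (2) and (3), no root of $\Lambda_\epsilon$ is orthogonal to $H_1$. After changing the identification by reflections and a sign, we assume that \emph{$H_1$ is ample}.

\subsection{Curves on $S$}\label{s:curves}
We need two consequences of the signature of $M$. First, suppose that $a,b\in M$ span a plane of signature $(1,1)$. Let $y\in\Lambda_\epsilon$ have $y^2\geq-2$, and put $k=y\cdot a$ and $m=y\cdot b$. The projection of $y$ to the plane has square at least $-2$, which means that
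\begin{equation}\label{e:hodge}
b^2k^2-2(a\cdot b)km+a^2m^2\leq2\big((a\cdot b)^2-a^2b^2\big).
\end{equation}
Second, let $e,f\in M$ be isotropic with $e\cdot f=1$. Then
\begin{equation}\label{e:ef}
y\in M,\quad y^2\geq0,\quad (e+f)\cdot y=1\quad\Longrightarrow\quad y\in\{e,f\}.
\end{equation}
Indeed, $y=me+(1-m)f+z$ with $m\in\Z$ and $z\perp e,f$, and both terms of $y^2=2m(1-m)+z^2$ are nonpositive.

\begin{lemma}\label{l:curves}
For $i=1,2$ the following hold on $S$.
\begin{enumerate}
\item $H_i$ is ample, and $K_i$, $e_i$, $f_i$ are nef.
\item $r$ is the class of a smooth rational curve. It is the only irreducible curve of $K_i$-degree $0$, and the only one of $H_i$-degree $1$.
\item $C_i$ is the class of a smooth rational curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be an irreducible curve. By Lemma~\ref{l:lat}(2), either $\bar\Gamma$ is a nonzero vector of the closed positive cone of $M$ (the \emph{first kind}), or $\Gamma$ is a root of $V$ (the \emph{second kind}). A curve of the first kind is positive on $H_i$ and $K_i$, and nonnegative on $e_i$ and $f_i$.

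(1) Let $\Gamma$ be of the second kind, and put $k=\Gamma\cdot H_1>0$ and $m=\Gamma\cdot H_2$. If $m\leq0$, then $k-m\geq4$ by \eqref{e:cong}. Then
\[
12k^2-30km+12m^2\geq12(k-m)^2>162,
\]
contradicting \eqref{e:hodge}. So $H_2$ is ample.

Now put $k=\Gamma\cdot H_i>0$ and $m=\Gamma\cdot K_i\in4\Z$. Here \eqref{e:hodge} reads
\begin{equation}\label{e:HK}
8k^2-24km+12m^2\leq96,
\end{equation}
which excludes $m\leq-4$. So $K_i$ is nef. The numbers $\Gamma\cdot e_i$ and $\Gamma\cdot f_i$ are even, their sum is nonnegative, and their product is at least $-1$ by \eqref{e:hodge}. So both are nonnegative.

(2) The root $r$ has $H_1$-degree $1$, so it is effective and irreducible. Suppose that $\Gamma\cdot K_i=0$. Then $\Gamma$ is of the second kind, and $\Gamma$, $r$ are roots of a negative definite lattice with $\Gamma\cdot r\equiv2\pmod4$. Hence $\Gamma=r$.

Suppose that $\Gamma\cdot H_i=1$. The number $m=\Gamma\cdot K_i$ is even because $K_i\in2M$, so \eqref{e:HK} gives $m\in\{0,2\}$. If $m=2$, then $\Gamma$ is of the first kind, and \eqref{e:ef} gives $\bar\Gamma\in\{e_i,f_i\}$. These classes have $H_i$-degree $3$. So $m=0$ and $\Gamma=r$.

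(3) By symmetry we take $i=1$. The class $N:=f_1+e_2$ is nef, with $N^2=2$, $N\cdot r=0$ and $N\cdot C_1=4$. The root $C_1$ is effective, and some component $\Gamma$ of it has $m:=\Gamma\cdot C_1<0$. Put $k=\Gamma\cdot N$, so that $0\leq k\leq4$. We show that $\Gamma=C_1$.

If $\Gamma$ were of the first kind, the reflected vector $\bar\Gamma+mC_1$ would be a nonzero vector of the closed positive cone. But its product with $N$ is $k+4m\leq0$. So $\Gamma$ is of the second kind, $k$ is even, and $m\equiv2\pmod4$. Now \eqref{e:hodge} reads $-2k^2-8km+2m^2\leq40$, which forces $m=-2$. The vector $\eta:=\frac12(C_1-\Gamma)$ lies in $M$ and satisfies
\[
\eta^2=\eta\cdot C_1=0,\qquad \eta\cdot N=2-k/2 .
\]
If $k=0$, then $\Gamma=r$ by the argument in (2), whereas $r\cdot C_1=2$. If $k=2$, then $\eta\in\{f_1,e_2\}$ by \eqref{e:ef}, whereas $f_1\cdot C_1=e_2\cdot C_1=2$. So $k=4$. Then $\eta$ is an isotropic vector of the negative definite lattice $N^\perp$, and $\eta=0$.
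\end{proof}

\subsection{Two scrolls}\label{s:scroll}

\begin{lemma}\label{l:dP}
The surface $S$ has an involution $\iota_i$ with invariant lattice $P_i\oplus\Z r$. The quotient $S/\iota_i$ is the blow-up of a quartic del Pezzo surface $B_i$ at a point, and $r$ is the preimage of the exceptional curve. The resulting map $\pi_i\colon S\to B_i$ satisfies
\[
\pi_i^*\Pic B_i=P_i,\qquad \pi_i^*(-K_{B_i})=K_i,\qquad \pi_{i*}H_i=-3K_{B_i}.
\]
\end{lemma}

\begin{proof}
The sublattice $P_i\oplus\Z r$ is primitive, because the coefficient of $H_1$ in $r$ is $-1$. Its discriminant group is $(\Z/2)^7$. Hence the map which is $1$ on it and $-1$ on its orthogonal complement is an integral Hodge isometry of $H^2(S,\Z)$. This map fixes $nK_i-r$, which is ample for $n\gg0$ by Lemma~\ref{l:curves}. By the Torelli theorem it is induced by an involution $\iota_i$.

By (N3) the fixed locus is a curve of genus $4$, so $S/\iota_i$ is a smooth rational surface. Its Picard lattice pulls back onto $P_i\oplus\Z r$, by comparison of determinants. No rational curve is fixed pointwise, so a smooth rational curve with invariant class is the preimage of a $(-1)$-curve. Contract the $(-1)$-curve under $r$ to obtain $B_i$. Then $\pi_i^*\Pic B_i=P_i$, and $K_i=\pi_i^*A$ with $A^2=4$. The class $A$ is ample by Lemma~\ref{l:curves}.

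Consider the sixteen roots $e_i+\lambda$ and $f_i+\lambda'$, where $\lambda\in s_i+D_i$ and $\lambda'\in t_i+D_i$ have length $1$. They span $P_i\otimes\Q$. Each such root $y$ is effective, and
\[
y\cdot K_i=2,\qquad y\cdot H_i=3,\qquad y\cdot r=0 .
\]
All $K_i$-degrees are even, so $y=\Gamma+nr$ with $\Gamma$ irreducible. Then $\Gamma^2=-2-2n^2$, and $n=0$. Thus $y$ is the preimage of a $(-1)$-curve of $B_i$, on which $A$ has degree $1$ and $\pi_{i*}H_i$ has degree $3$. It follows that $A=-K_{B_i}$ and $\pi_{i*}H_i=3A$.
\end{proof}

We write $A_i$ for $-K_{B_i}$ and for its pull-backs.

\begin{lemma}\label{l:scroll}
The sheaf $E_i:=\pi_{i*}\OO_S(H_i)$ is locally free of rank $2$. Let $Y_i=\PP(E_i)$ be its bundle of rank one quotients, and let $\xi_i=\OO_{Y_i}(1)$. Then $S$ embeds in $Y_i$ as an anticanonical divisor, of class $2\xi_i-A_i$. The class $\xi_i$ is ample, and
\[
\xi_i|_S=H_i,\qquad \xi_i^3=10,\qquad \chi(Y_i,\xi_i)=8 .
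\]
\end{lemma}

\begin{proof}
We drop the index $i$. Away from the point $\pi(r)$, the map $\pi$ is finite and flat of degree $2$. There $E$ is locally free, and $\pi^*E\to\OO_S(H)$ embeds $S$ in $\PP(E)$.

At $\pi(r)$ the branch curve has a node $z_1z_2=0$, since $\iota$ has two fixed points on $r$. Over a small neighborhood, $S$ is the minimal resolution of the double cover, namely
\[
\{z_1T_0^2=z_2T_1^2\}\subset B\times\PP^1 .
\]
A line bundle near $r$ is determined by its degree on $r$, so $\OO_S(H)$ is locally the restriction of $\OO_{\PP^1}(1)$. Hence $E$ is locally free with basis $T_0,T_1$, the map $S\to\PP(E)$ is an embedding, and $R^1\pi_*\OO_S(H)=0$.

The class $K_Y+S$ has degree $0$ on the fibers of $Y\to B$, so it is pulled back from $B$. It is trivial on $S$ and $\pi^*$ is injective, so $K_Y+S=0$. The branch curve lies in $|2A|$. Therefore $\det E=\pi_*H-A=2A$, and
\[
S=-K_Y=2\xi-\det E+A=2\xi-A .
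\]
Now $12=S\cdot\xi^2=2\xi^3-2A^2$ gives $\xi^3=10$, and $\chi(Y,\xi)=\chi(S,H)=8$.

For small $\delta>0$ the class $A+(1+\delta)S$ is nef. Indeed, its restriction to $S$ is close to $2H$, and it is nonnegative on curves not contained in $S$. On the other hand $A+\delta S$ is ample, since $S$ is ample relative to $B$. So $2\xi=A+S$ is ample.
\end{proof}

\subsection{Gluing and smoothing}\label{s:glue}
Let $Z_i$ be the blow-up of $Y_i$ along the smooth rational curve $C_i\subset S$. We write $S$ for its strict transform, and $\xi_i$ for its pull-back. Then $(Z_i,S)$ is a block, and the normal bundle of $S$ in $Z_i$ is
\[
2H_i-K_i-C_i=H_{3-i}-H_i .
\]

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
We check the hypotheses of Proposition~\ref{p:smooth}. Condition (a) holds with $u=H_2-H_1$.

The class $\xi_i+S$ restricts to $H_{3-i}$ on $S$, so it is nef on $Z_i$. The class $\xi_i+\delta S$ is ample for small $\delta>0$, since $S$ is ample relative to $Y_i$. So $\xi_i+\frac12S$ is ample. Its restriction to $S$ is $\frac12(H_1+H_2)$ for both $i$, which gives (b).

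The image of $H^2(Z_i,\Z)$ is $P_i+\Z H_1+\Z H_2$. The two images generate $\Lambda_\epsilon=\Pic S$, which gives (c).

Let $X_\epsilon$ be the smoothing. We have $b_2(Z_i)=8$ and $e(Z_i)=18$. Hence $b_2(X_\epsilon)=1$ and $e(X_\epsilon)=-12$, so $b_3(X_\epsilon)=16$. The line bundles $\xi_1$ and $\xi_2+S$ both restrict to $H_1$, and they glue to a line bundle $L$. We find
\[
L^3=\xi_1^3+(\xi_2+S)^3=\xi_1^3+\xi_2^3+(H_1^2+H_1\cdot H_2+H_2^2)=59 .
\]
As $59$ is prime, $L$ is the ample generator of $H^2(X_\epsilon,\Z)$. Finally,
\[
\chi(L)=\chi(Z_1,\xi_1)+\chi(Z_2,\xi_2)=16,
\]
and $\chi(L)=\frac16L^3+\frac1{12}c_2\cdot L$ gives $c_2\cdot L=74$.
\end{proof}

The assumptions of Section~\ref{s:deg} hold for $X_\epsilon$.

\section{Comparison of the invariants}\label{s:4}

We write $\Theta_i^\epsilon(g,n,\mu)$ for the classes of Section~\ref{s:deg} attached to $(Z_i,S_\epsilon)$. The sums \eqref{e:deg} for $X_0$ and $X_1$ run over the same set of graphs.

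\subsection{Trees}
The space $V_\Q$ is a subspace of both $H^2(S_0,\Q)$ and $H^2(S_1,\Q)$.

\begin{proposition}\label{p:V}
Fix $i$, $g$, $n$ and $\mu=(\mu_1,\dots,\mu_k)$. If $k=0$, the number $\Theta_i^\epsilon(g,n,\mu)$ is independent of $\epsilon$. If $k\geq1$, each map \eqref{e:op} defined by $\Theta_i^\epsilon(g,n,\mu)$ sends $V_\Q^{\otimes(k-1)}$ into $V_\Q$, and its restriction to $V_\Q^{\otimes(k-1)}$ is independent of $\epsilon$.
\end{proposition}

\begin{proof}
\textbf{1}. \emph{The lattice of one side.} Let
\[
\Lambda^i:=\Lambda_\epsilon\cap(M\oplus D_i^*)=V+P_i .
\]
This is a primitive sublattice of rank $10$, and as a lattice it does not depend on $\epsilon$. Since $2D_i^*\subset D_i$, it has the isometry
\[
\tau(x+\lambda_i):=x-\lambda_i .
\]
The fixed space of $\tau$ is $V_\Q$, and $\tau(P_i)=P_i$.

The discriminant group of $\Lambda^i$ is a $2$-group. It has at most $8$ generators, because $e_i+s_i$ and $H_i$ span a sublattice of odd determinant. By (N2), the primitive embedding $\Lambda^i\subset\Lambda_{K3}$ is unique up to isometry, and its complement has the form $U\oplus T$.

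\textbf{2}. \emph{A connected family of blocks.} Let $\Omega$ be the moduli space of marked $K3$ surfaces on which $\Lambda^i$ is algebraic and $H_1$ is ample. It is the complement of a locally finite union of hypersurfaces in the period domain of $U\oplus T$, and it carries a universal family. It has two connected components. They are exchanged by the isometry of $\Lambda_{K3}$ which is $-1$ on $U$ and $1$ on $U^\perp$, and this isometry fixes $\Lambda^i$ pointwise. Fix one component $\Omega^+$.

Call a point of $\Omega^+$ \emph{good} if $H_2$ is ample, $r$ and $C_i$ are classes of smooth rational curves, and the conclusion of Lemma~\ref{l:dP} holds for our index $i$. At a good point, Lemma~\ref{l:scroll} and the blow-up of $C_i$ produce a block $(Z_i,S)$ with its line bundle $\xi_i$.

The good points form an open set, over which these blocks vary locally in smooth projective families. Indeed, ampleness is open, and a smooth rational curve on a $K3$ surface deforms as long as its class stays algebraic. The involution deforms by the local Torelli theorem, because its invariant lattice lies in $\Lambda^i$. The contraction of the $(-1)$-curve deforms with it. Finally, the formation of $E_i$ commutes with base change, since $R^1\pi_{i*}\OO_S(H_i)=0$.

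The proofs of Lemmas~\ref{l:curves} and \ref{l:dP} apply without change to a surface with $\Pic S=\Lambda^i$. So the good set contains the complement of a countable union of hypersurfaces in $\Omega^+$. In particular it is connected.

\textbf{3}. \emph{Algebraicity.} By deformation invariance, the class $\Theta_i(g,n,\mu)$, read through the marking, is the same at all good points. For $k\geq1$, fix one of the maps \eqref{e:op} and vectors $x_1,\dots,x_{k-1}\in V_\Q$. Let $y\in\Lambda_{K3}\otimes\Q$ be the value of the map on these vectors. The class $\Theta_i(g,n,\mu)$ is algebraic, so $y$ is algebraic at every good point. Taking a point with $\Pic S=\Lambda^i$, we get $y\in\Lambda^i\otimes\Q$.

\textbf{4}. \emph{Symmetry.} Let $j_\epsilon\colon\Lambda^i\to\Pic S_\epsilon$ be the inclusion. By Steps 1 and 2, each of the pairs
\[
(S_0,j_0),\qquad (S_1,j_1),\qquad (S_0,j_0\circ\tau)
\]
can be marked so as to give a good point of $\Omega^+$. Comparing the first two proves the independence of $\epsilon$. The first and the third give the same triple $(Z_i,S_0,\xi_i)$, because $\tau$ fixes $V$ pointwise and preserves $P_i$. They also give the same classes $x_1,\dots,x_{k-1}$ on $S_0$. Therefore $j_0(y)=j_0(\tau y)$, and $y\in V_\Q$.
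\end{proof}

\begin{corollary}\label{c:tree}
If $G$ is a tree, its terms in \eqref{e:deg} for $X_0$ and $X_1$ are equal.
\end{corollary}

\begin{proof}
A tree without edges is covered by the case $k=0$. Otherwise choose an edge, and orient all other edges towards it. Contract the tensors starting from the leaves. A leaf produces a class in $H^2(S,\Q)$, and every other vertex applies a map \eqref{e:op} to the classes it receives. By Proposition~\ref{p:V} and induction, all these classes lie in $V_\Q$ and are independent of $\epsilon$. The bracket in \eqref{e:deg} is the product of the two classes which arrive at the chosen edge.
\end{proof}

\subsection{The first loop}
Let $G_\circ$ be the graph with two vertices joined by two edges of weight $1$, with $g_v=0$ and $n_v=1$ at both vertices.

\begin{lemma}\label{l:graphs}
Suppose that $G$ is not a tree and has a nonzero term in \eqref{e:deg}. Then $d\geq4$. If $(g,d)=(1,4)$, then $G=G_\circ$.
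\end{lemma}

\begin{proof}
Since $\xi_i$ is ample on $Y_i$, a relative stable map with $n=0$ and $k\geq1$ is contracted in $Y_i$ to a point of $C_i$. The image of $\ev$ then has dimension at most $1$. So $\Theta_i^\epsilon(g,0,\mu)=0$ for $k\geq2$, and every vertex on a cycle of $G$ has $n_v\geq1$. A cycle has at least two vertices and two edges. Both assertions now follow from \eqref{e:gd}.
\end{proof}

Let $\Gamma_i\subset S\times S$ be the graph of $\iota_i$, and $\Delta$ the diagonal.

\begin{lemma}\label{l:two}
There are rational numbers $a_i$, $b_i$, independent of $\epsilon$, such that
\[
\Theta_i^\epsilon\big(0,1,(1,1)\big)=[\Gamma_i]+a_i[\Delta]+b_i[r\times r].
\]
\end{lemma}

\begin{proof}
The image in $Y_i$ of a relative stable map with $n=1$ is an irreducible curve $F$ with $\xi_i\cdot F=1$. The two contact points lie in $F\cap S$. If $F\subset S$, then $F=r$ by Lemma~\ref{l:curves}(2). Otherwise, on $Y_i$,
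\[
S\cdot F=2-A_i\cdot F\leq2,
\]
with equality only if $F$ is a fiber of $Y_i\to B_i$. In this case the contact points are therefore equal or exchanged by $\iota_i$. Hence the image of $\ev$ lies in the union of the three irreducible surfaces $\Gamma_i$, $\Delta$ and $r\times r$. Our class is a combination of their fundamental classes.

Over a general point $(p,\iota_ip)$ of $\Gamma_i$ there is exactly one relative stable map. It is the fiber through $p$, which misses $C_i$, is transverse to $S$, and has trivial normal bundle. It is unobstructed, and $\ev$ is birational onto $\Gamma_i$ near it. So the coefficient of $[\Gamma_i]$ is $1$.

On $V_\Q$ the classes $[\Delta]$ and $[r\times r]$ act as the identity and as an operator of rank one. The class $[\Gamma_i]$ acts as the involution which fixes $e_i$, $f_i$, $r$ and is $-1$ on their orthogonal complement, and this does not depend on $\epsilon$. So $a_i$ and $b_i$ are independent of $\epsilon$ by Proposition~\ref{p:V}.
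\end{proof}

\begin{lemma}\label{l:trace}
The intersection number $\Gamma_1\cdot\Gamma_2$ for $S_1$ exceeds the one for $S_0$ by $8$.
\end{lemma}

\begin{proof}
By the Lefschetz formula, $\Gamma_1\cdot\Gamma_2=2+\Tr(\iota_1^*\iota_2^*\mid H^2(S,\Q))$. Both involutions preserve the orthogonal decomposition
\[
H^2(S,\Q)=V_\Q\oplus(D_1\oplus D_2)_\Q\oplus(\Lambda_\epsilon^\perp)_\Q .
\]
On the first summand their actions do not depend on $\epsilon$, and on the last both act by $-1$. On the middle summand $\iota_i^*=2\Pi_i-1$, where $\Pi_i$ is the orthogonal projection onto $(D_i)_\Q$. The trace there is $4\Tr(\Pi_1\Pi_2)-8$. The definition of $Q_\epsilon$ gives
\[
\Pi_1(\lambda_2)=\tfrac\epsilon2\,\theta\lambda_2\in (D_1)_\Q,\qquad
\Pi_2(\lambda_1)=-\tfrac\epsilon2\,\theta\lambda_1\in (D_2)_\Q .
\]
So $\Pi_1\Pi_2$ acts on $(D_1)_\Q$ as $-\frac14\epsilon^2\theta^2=\frac\epsilon2$, and $\Tr(\Pi_1\Pi_2)=2\epsilon$.
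\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2) and (3)]
If $g=0$, every graph in \eqref{e:deg} is a tree. If $d\leq3$, only trees contribute, by Lemma~\ref{l:graphs}. Corollary~\ref{c:tree} gives (2).

For $(g,d)=(1,4)$ the trees contribute equally to $X_0$ and $X_1$. The only other graph is $G_\circ$, which has two automorphisms. By Lemma~\ref{l:two} its term is
\[
\frac12\big([\Gamma_1]+a_1[\Delta]+b_1[r\times r]\big)\cdot\big([\Gamma_2]+a_2[\Delta]+b_2[r\times r]\big).
\]
For both values of $\epsilon$ we have
\[
\Gamma_i\cdot\Delta=-6,\qquad \Delta^2=24,\qquad (r\times r)^2=4,
\]
\[
\Gamma_i\cdot(r\times r)=\Delta\cdot(r\times r)=-2 .
\]
So only $\frac12\Gamma_1\cdot\Gamma_2$ depends on $\epsilon$, and Lemma~\ref{l:trace} gives
\[
\GW_{1,4}(X_1)-\GW_{1,4}(X_0)=\tfrac12\cdot8=4 .\qedhere
\]
\end{proof}

\begin{remark}
\textbf{(1)} The term $\frac12\Gamma_1\cdot\Gamma_2$ has a simple geometric meaning. Suppose that two points $p\neq q$ of $S$ are exchanged by both involutions. The fiber of $Y_1$ through $p$ and $q$ and the fiber of $Y_2$ through $p$ and $q$ then form a cycle of two rational curves. Such cycles are the expected limits of elliptic quartics on $X_\epsilon$.

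\textbf{(2)} Since $\GW_{1,4}$ is a symplectic invariant, $X_0$ and $X_1$ are not symplectomorphic. One smooth $6$-manifold with $b_2=1$ thus carries two cohomologous Calabi--Yau K\"ahler forms which have the same quantum cohomology and are distinguished by genus one curves.
\end{remark}

\begin{thebibliography}{CHNP}

\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Holomorphic anomalies in topological field theories}, Nuclear Phys. B 405 (1993), 279--304.

\bibitem[CL]{CL} Y.-C.~Chou and Y.-P.~Lee, \emph{Quantum $K$-invariants and Gopakumar--Vafa invariants II. Calabi--Yau threefolds at genus zero}, arXiv:2305.08480.

\bibitem[CHNP]{CHNP} A.~Corti, M.~Haskins, J.~Nordstr\"om and T.~Pacini, \emph{$G_2$-manifolds and associative submanifolds via semi-Fano $3$-folds}, Duke Math. J. 164 (2015), 1971--2092.

\bibitem[Co]{Co} K.~Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. 164 (2006), 561--601.

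\bibitem[CGN]{CGN} D.~Crowley, S.~Goette and J.~Nordstr\"om, \emph{An analytic invariant of $G_2$ manifolds}, arXiv:1505.02734.

\bibitem[ES]{ES} C.~van Enckevort and D.~van Straten, \emph{Monodromy calculations of fourth order equations of Calabi--Yau type}, arXiv:math/0412539.

\bibitem[EFM]{EFM} D.~Eriksson, G.~Freixas i Montplet and C.~Mourougane, \emph{On genus one mirror symmetry in higher dimensions and the BCOV conjectures}, arXiv:1911.06734.

\bibitem[G+]{G+} N.~Gendler, N.~MacFadden, L.~McAllister, J.~Moritz, R.~Nally, A.~Schachner and M.~Stillman, \emph{Counting Calabi--Yau threefolds}, arXiv:2310.06820.

\bibitem[GT]{GT} A.~Givental and V.~Tonita, \emph{The Hirzebruch--Riemann--Roch theorem in true genus-$0$ quantum $K$-theory}, arXiv:1106.3136.

\bibitem[GV]{GV} R.~Gopakumar and C.~Vafa, \emph{M-theory and topological strings II}, arXiv:hep-th/9812127.

\bibitem[Gr]{Gr} M.~Gross, \emph{The deformation space of Calabi--Yau $n$-folds with canonical singularities can be obstructed}, in Mirror Symmetry II, Amer. Math. Soc., 1997, 401--411.

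\bibitem[Hu]{Hu} D.~Huybrechts, \emph{Lectures on $K3$ surfaces}, Cambridge University Press, 2016.

\bibitem[KN]{KN} Y.~Kawamata and Y.~Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. 118 (1994), 395--409.

\bibitem[KKRS]{KKRS} A.~Klemm, M.~Kreuzer, E.~Riegler and E.~Scheidegger, \emph{Topological string amplitudes, complete intersection Calabi--Yau spaces and threshold corrections}, arXiv:hep-th/0410018.

\bibitem[Le]{Le} N.-H.~Lee, \emph{Calabi--Yau construction by smoothing normal crossing varieties}, arXiv:math/0604596.

\bibitem[Li]{Li} J.~Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002), 199--293.

\bibitem[MP]{MP} D.~Maulik and R.~Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006), 887--918.

\bibitem[Mc]{Mc} J.~McGovern, \emph{New examples of abelian D4D2D0 indices}, arXiv:2412.01149.

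\bibitem[Ni1]{N1} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. 14 (1980), 103--167.

\bibitem[Ni2]{N2} V.~V.~Nikulin, \emph{Factor groups of groups of automorphisms of hyperbolic forms with respect to subgroups generated by $2$-reflections. Algebrogeometric applications}, J. Soviet Math. 22 (1983), 1401--1475.

\bibitem[Ru]{Ru} Y.~Ruan, \emph{Topological sigma model and Donaldson-type invariants in Gromov theory}, Duke Math. J. 83 (1996), 461--500.

\bibitem[Te]{Te} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012), 525--588.

\bibitem[Ty]{Ty} A.~N.~Tyurin, \emph{Fano versus Calabi--Yau}, arXiv:math/0302101.

\bibitem[Wa]{Wa} C.~T.~C.~Wall, \emph{Classification problems in differential topology V. On certain $6$-manifolds}, Invent. Math. 1 (1966), 355--374.

\bibitem[Zi]{Zi} A.~Zinger, \emph{The reduced genus $1$ Gromov--Witten invariants of Calabi--Yau hypersurfaces}, J. Amer. Math. Soc. 22 (2009), 691--737.

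\end{thebibliography}

\end{document}
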